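\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\GW}{\mathrm{GW}^{X,\mathrm{fd}}_{g,\beta,m}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\title{A short proof of asymptotic enumerativity for Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beheshti, Lehmann, Lian, Riedl, Starr and Tanimoto proved that the fixed-domain Gromov-Witten invariants of a smooth hypersurface of degree $d$ in $\PP^n$ are enumerative in large degree if $d\le (n+3)/3$, or if $d\le n-2$ and the hypersurface is general. We give a short proof which treats all genera at once and never degenerates the domain curve. It improves the first bound to the optimal $d\le (n+2)/2$. The same argument recovers their theorem on Fano threefolds without any classification.
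\end{abstract}

\maketitle

\section{Introduction}

Fix a general pointed curve $(C,q_1,\ldots,q_m)$ and general points $p_1,\ldots,p_m$ on a complex Fano manifold $X$. How many maps $C\to X$ of a given class send each $q_i$ to $p_i$? Gromov-Witten theory supplies a virtual answer, often by a simple formula \cite{BP21}, but this answer may include contributions from maps with reducible domain. Beheshti, Lehmann, Lian, Riedl, Starr and Tanimoto \cite{BLLRST} showed that on many hypersurfaces and threefolds no such maps occur once $m$ is large. In this paper we deduce both results from one elementary bound on the dimension of the space of maps from $C$ to $X$.

\subsection{Fixed-domain invariants}
Let $N=\dim X$. Throughout, the integers $g,m\ge 0$ and the curve class $\beta$ satisfy $2g-2+m>0$ and
\begin{equation}\label{eq:fd}
-K_X\cdot\beta=N(m+g-1).
\end{equation}
Stabilizing the domain and evaluating at the marked points gives a proper morphism
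\[
\phi:\Mbar_{g,m}(X,\beta)\to\Mbar_{g,m}\times X^m .
\]
By \eqref{eq:fd}, the virtual class pushes forward to a multiple of the fundamental class of the target. This multiple is the \emph{fixed-domain invariant} $\GW$.

\begin{defi}[\cite{BLLRST}]
The invariant $\GW$ is \emph{enumerative} if the general fiber of $\phi$ is a set of $\GW$ reduced points, each a map with smooth domain. If this holds whenever $m$ is large in terms of $X$ and $g$, then $X$ satisfies \emph{asymptotic enumerativity} in genus $g$.
\end{defi}

\subsection{Results}
Our main result concerns hypersurfaces.

\begin{theo}\label{theo:main}
Let $X\subset\PP^n$, $n\ge2$, be a smooth hypersurface of degree $d$. Assume that either
\begin{itemize}
\item[(1)] $X$ is general and $d\le n-2$, or
\item[(2)] $d\le (n+2)/2$.
\end{itemize}
Then $\GW$ is enumerative whenever $m\ge(2n+5)g$. In particular, asymptotic enumerativity holds for $X$ in every genus.
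\end{theo}

This contains \cite[Theorem 1.12]{BLLRST}, where (2) reads $d\le(n+3)/3$ and the bound on $m$ is not explicit. It also covers the range $d\le (n+1)/2$ predicted there and the case of cubic fourfolds, which was left open. The counterexamples of \cite{BLLRST} show that (2) is optimal; see Example \ref{exam:fermat}.

The other positive theorem announced in that paper, \cite[Theorem 1.9]{BLLRST}, takes only a few more lines. An \emph{anticanonical line} is a rational curve of anticanonical degree $1$.

\begin{theo}\label{theo:threefold}
Let $X$ be a smooth Fano threefold in which no divisor is swept out by anticanonical lines. Then $\GW$ is enumerative whenever $m\ge 35g$.
\end{theo}

Here is the idea. A map in the general fiber of $\phi$ consists of a map $u:C\to X$ together with some rational trees. Each tree forces $u$ to move with one more parameter than expected, so we need to bound the dimension of $\Mor(C,X)$. We do this by creating base points, one after another, at a single point $q\in C$. At each step the value at $q$ jumps along a rational curve, and the old and new values trace out a correspondence $I\subset X\times X$. The dimension lost in the step is governed by the fibers of one projection of $I$, which can be large. However, the difference between the fiber dimensions of the two projections telescopes from one step to the next, so \emph{only their average matters} (Theorem \ref{theo:dim}). For lines on a smooth hypersurface, a tangent space computation bounds this average (Proposition \ref{prop:lines}).

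Apart from standard facts on deformation theory and stable maps, the proofs of Theorem \ref{theo:main}(2) and Theorem \ref{theo:threefold} are self-contained. Theorem \ref{theo:main}(1) uses one further input, the theorem of Riedl and Yang on rational curves in general hypersurfaces (Theorem \ref{theo:RY}), on which the original proof also relies.

\subsection{History}
Asymptotic enumerativity goes back to work on Grassmannians \cite{BDW96}. Lian and Pandharipande \cite{LP} raised the question for all Fano manifolds and settled it for homogeneous spaces and for hypersurfaces with $n-1>(d+1)(d-2)$. The proof in \cite{BLLRST} builds on theirs by bounding $h^1(f^*T_X)$ for all $f$ in a general fiber of $\phi$. For this it computes the dimensions of spaces of chains of lines and conics, specializes a rational domain to a chain, runs two inductions on the resulting configurations, and reduces higher genus to genus $0$ by a further degeneration. Threefolds are handled separately, through the classification of surfaces with large Fujita invariant. We need none of these steps. We do not recover the description in \cite[Theorem 4.3]{BLLRST} of how enumerativity can fail on threefolds that do contain lines.

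Several of our ingredients are borrowed. The comparison of rational trees with excess dimension in \S\ref{sect:trees} follows \cite[\S2]{LP} and \cite[Lemma 5.4]{BLLRST}, and the vanishing argument there is that of \cite[Proposition 13]{LP}. The creation of a base point is a form of Mori's Bend-and-Break \cite{Mori79}, which Harris, Roth and Starr \cite{HRS04} used to reduce dimension counts to curves of low degree. The relation between base points and rational trees is familiar from quasimap theory \cite{Giv96}. The second half of the proof of Proposition \ref{prop:lines} is an argument of Beheshti and Riedl \cite[\S2.1]{BR21}. What we add is the averaging, in Theorem \ref{theo:dim} and in Proposition \ref{prop:lines}.

Among recent results, the closest is due to Jovinelly, Lehmann and Riedl \cite{JLR26}. By breaking curves on towers of blow-ups, they prove that $\dim_{[u]}\Mor(C,X)\le -K_X\cdot u_*C+N$ in case (1). This is better by $g$ than the bound we obtain in that case. For arbitrary smooth hypersurfaces, the circle method gives such bounds when $n$ is exponentially large in $d$ \cite{BV17,HL24}; compare Corollary \ref{coro:dim}. Yu \cite{Yu26} has recently proved the de Jong-Debarre conjecture on the dimension of the space of lines. These results are not used below.

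\section{Background}

We work over $\CC$. Let $X$ be a smooth projective variety of dimension $N\ge1$ with an ample divisor $A$. Degrees of curves in $X$ are measured against $A$.

For a smooth projective curve $C$ of genus $g$, let $\Mor_e(C,X)$ be the scheme of maps $u:C\to X$ of degree $e$. Its tangent space at $u$ is $H^0(u^*T_X)$. Its dimension at $u$ is at least the expected dimension $\chi(u^*T_X)=-K_X\cdot u_*C+N(1-g)$, and it is smooth of this dimension if $H^1(u^*T_X)=0$.

A nonconstant map $u:\PP^1\to X$ is \emph{free} if $u^*T_X$ is globally generated. For any $x\in X$, the free maps with $u(0)=x$ form a smooth scheme of dimension $-K_X\cdot u_*\PP^1$ at $u$. Given a bound on the degree, there is a dense open $U\subset X$ such that every nonconstant map $\PP^1\to X$ within that bound whose image meets $U$ is free. See \cite[\S\S II.1, II.3]{Kollar}.

\subsection{Pairs of points joined by rational curves}
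For $k\ge1$, let $\Gamma_k\subset X\times X$ be the set of pairs of points that coincide or lie on a connected union of rational curves of total degree at most $k$. It is closed, being the union of the diagonal and the images of the spaces $\Mbar_{0,2}(X,k')$ for $1\le k'\le k$. Write $\Gamma_k(x)=\{y\mid (x,y)\in\Gamma_k\}$.

\begin{defi}
The \emph{width} of an irreducible closed subset $I\subset X\times X$ is the average of the general fiber dimensions of its two projections:
\[
w(I)=\dim I-\tfrac12\bigl(\dim\pr_1(I)+\dim\pr_2(I)\bigr).
\]
We let $w_k$ be the largest width of an irreducible closed subset of $\Gamma_k$.
\end{defi}

Since $\Gamma_k$ is symmetric and $I\subset\pr_1(I)\times\pr_2(I)$, we have
\begin{equation}\label{eq:trivial}
w_k\le\max_{x\in X}\dim\Gamma_k(x)\qquad\text{and}\qquad w_k\le\tfrac12\dim\Gamma_k\le N.
\end{equation}

When $-K_X=rA$ for a positive integer $r$, we consider the following condition.
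\begin{itemize}
\item[$(*)$] There is a dense open $U\subset X$ with $\dim(\Gamma_k(x)\cap U)\le rk-1$ for all $x\in X$ and $k\ge1$.
\end{itemize}
It is automatic under a numerical hypothesis like that of \cite[Proposition 22(ii)]{LP}.

\begin{lemm}\label{lemm:star}
Suppose that $-K_X=rA$ and that every rational curve in $X$ has degree at least $s$, where $2rs>N$. Then $(*)$ holds.
\end{lemm}

\begin{proof}
Choose $U$ so that all rational curves of degree less than $2s$ meeting $U$ are free. If $k\ge 2s$, then $rk-1\ge N$ and there is nothing to prove. If $k<2s$, a union of rational curves of total degree at most $k$ is irreducible. Hence each $y\ne x$ in $\Gamma_k(x)\cap U$ equals $u(\infty)$ for a free map $u$ of degree at most $k$ with $u(0)=x$. Such maps depend on at most $rk$ parameters, and rescaling $\PP^1$ does not change $u(\infty)$.
\end{proof}

\section{A criterion for enumerativity}

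In this section we bound the dimension of $\Mor_e(C,X)$ in terms of the widths $w_k$, and then use the bound to exclude reducible domains.

\subsection{Spaces of maps}

\begin{theo}\label{theo:dim}
Let $c$ be a real number with $w_k+1\le ck$ for all $k\ge1$. Then for every smooth projective curve $C$ of genus $g$ and every $e\ge0$,
\[
\dim\Mor_e(C,X)\le ce+N+g.
\]
\end{theo}

Embed $X$ by a multiple $\ell A$ in the space $\PP(V)$ of lines in a vector space $V$. (For hypersurfaces, take $\ell=1$.) Fix a line bundle $L$ of degree $\ell e$ on $C$, a point $q\in C$, a local coordinate $t$ at $q$, and a trivialization of $L$ near $q$. The maps $u:C\to X$ with $u^*\cO(1)\cong L$ form a locally closed subset of $\PP(H^0(L)\otimes V)$. Let $Q$ be its closure. A point $f\in Q$ is a tuple of sections which satisfy the equations of $X$ but may have common zeros. Expand it at $q$ as
\[
f=v\,t^{a}+(\text{higher terms}),\qquad 0\neq v\in V,
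\]
and set $\ord(f)=a/\ell\in[0,e]$ and $\ev(f)=[v]\in X$.

\begin{lemm}\label{lemm:jump}
Let $(f_\tau)$ be a family in $Q$ over a smooth pointed curve $(\Delta,0)$, with $\ord(f_\tau)=j$ for $\tau\ne0$ and $\ord(f_0)=j+k>j$. Then $\ev(f_0)$ and $\lim_{\tau\to0}\ev(f_\tau)$ coincide or lie on a connected union of rational curves of total degree at most $k$. Moreover, $\ord$ takes only integer values on $Q$.
\end{lemm}

\begin{proof}
In the local ring of $\Delta\times C$ at $o=(0,q)$, write $f=t^{\ell j}hf'$, where $h$ is a function and the entries of $f'$ have no common factor. The restriction of $f'$ to $C_0=\{0\}\times C$ vanishes at $o$ to some order $a\le\ell k$. Let $\pi$ be a sequence of point blow-ups over $o$ after which the entries of $f'$ generate an invertible ideal $\cO(-B)$, with $B$ exceptional. Near $\pi^{-1}(o)$, the tuple $f'$ defines a morphism $\Phi$ to $X$ with $\Phi^*\cO(1)\cong\cO(-B)$. Write $\pi^*C_0=C_0'+E$, where $C_0'$ is the strict transform, so that $E$ contains every exceptional curve. Since $B\cdot\pi^*C_0=0$,
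\[
\ell\deg\Phi_*E=-B\cdot E=B\cdot C_0'=a.
\]
Thus $\Phi(\pi^{-1}(o))$ is a point or a connected union of rational curves of total degree at most $k$. It contains the two given points, because $\pi^{-1}(o)$ meets the strict transforms of $C_0$ and of $\Delta\times\{q\}$.

Any $f_0\in Q$ is the limit of a family in which $f_\tau$ has no zeros for $\tau\neq0$. For such a family $j=0$, and $h$ is a unit because the zero set of $f$ is finite. So $\ord(f_0)=a/\ell=\deg\Phi_*E$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:dim}]
For $0\le j\le e$ the set $Q_j=\{\ord=j\}$ is locally closed in $Q$, and $\ev:Q_j\to X$ is a morphism. We claim that if $M$ is an irreducible closed subset of $Q_j$ and $Z=\overline{\ev(M)}$, then
\begin{equation}\label{eq:claim}
\dim M\le c(e-j)+\tfrac12(N+\dim Z).
\end{equation}
The case $j=0$ shows that the fibers of $\Mor_e(C,X)\to\Pic^{\ell e}(C)$ have dimension at most $ce+N$, which proves the theorem.

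We use descending induction on $j$. If $\dim M=\dim Z$ the claim is clear, so assume $\dim M>\dim Z$. Let $Y\subset Q\times Z$ be the closure of the graph of $\ev|_M$. For $(f,y)\in Y$, the coefficient of $t^{\ell j}$ in $f$ lies on the line $y\subset V$. It therefore defines a nonzero section $\sigma$ of $\cO(1,-1)|_Y$, which vanishes exactly where $\ord(f)>j$. Every fiber of $Y\to Z$ is projective of positive dimension, and $\cO(1,-1)$ is ample on it, so $\sigma$ has a zero on every fiber. Hence some irreducible component $D$ of $\{\sigma=0\}$ maps onto $Z$, and $\dim D=\dim M-1$.

On a dense open subset $D^\circ\subset D$ we have $\ord(f)=j+k$ for a fixed $k\ge1$. Let $M'$ be the closure in $Q_{j+k}$ of the projection of $D^\circ$, let $Z'=\overline{\ev(M')}$, and let
\[
I=\overline{\{(\ev(f),y)\mid (f,y)\in D^\circ\}}\subset X\times X.
\]
The projections of $I$ are $Z'$ and $Z$. Each point of $D^\circ$ is a limit of points of the graph, so $I\subset\Gamma_k$ by Lemma \ref{lemm:jump}. A general fiber of $D^\circ\to M'$ embeds in a general fiber of $I\to Z'$, whose dimension is $\dim I-\dim Z'=w(I)+\frac12(\dim Z-\dim Z')$. Therefore
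\begin{align*}
\dim M=1+\dim D&\le 1+w(I)+\tfrac12(\dim Z-\dim Z')+\dim M'\\
&\le ck+\tfrac12(\dim Z-\dim Z')+c(e-j-k)+\tfrac12(N+\dim Z'),
\end{align*}
by the hypothesis on $w_k$ and the claim for $M'$. This is \eqref{eq:claim}.
\end{proof}

\subsection{Counting rational trees}\label{sect:trees}

\begin{prop}\label{prop:criterion}
Suppose that $-K_X=rA$, that $(*)$ holds, and that every rational curve in $X$ has degree at least $s\ge1$. Let $\epsilon\ge0$ satisfy $w_k+1\le(r+\epsilon)k$ for all $k\ge1$. If $\beta$ has degree $e$ and
\begin{equation}\label{eq:criterion}
(1+\epsilon s)(m-g)>\epsilon e+(N+1)g,
\end{equation}
then $\GW$ is enumerative.
\end{prop}

\begin{proof}
Call a stable map $f$ \emph{good} if its domain is smooth and $H^1(f^*T_X(-\sum q_i))=0$. This is an open condition. At a good map $H^1(f^*T_X)=0$, so the moduli stack is smooth there and its virtual class is its fundamental class \cite{BF97}. By \eqref{eq:fd} the evaluation $H^0(f^*T_X)\to\bigoplus_i T_{f(q_i)}X$ is bijective, so $\phi$ is \'etale at $f$. As $\phi$ is proper with irreducible target, it suffices to find one fiber containing only good maps.

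Fix a smooth curve $C$ of genus $g$ and general points $q_1,\dots,q_m\in C$. Then $H^1(\cO_C(D))=0$ whenever $D$ is a sum of $g$ distinct $q_i$. Choose a general $p=(p_1,\ldots,p_m)\in U^m$.

\emph{Step 1: maps from $C$.} Suppose that $u:C\to X$ has degree at most $e$ and that $u(q_i)=p_i$ for all $i$ in a subset $J$. Then
\begin{equation}\label{eq:onto}
H^0(u^*T_X)\to\bigoplus_{i\in J}T_{p_i}X\quad\text{is surjective.}
\end{equation}
Indeed, we may partition the maps of degree at most $e$ into finitely many smooth varieties and apply generic smoothness to their evaluation maps to $X^J$. If $|J|>g$, let $D$ be the sum of $g$ of the points indexed by $J$. By \eqref{eq:onto}, there are $N$ sections of $u^*T_X$ which vanish on $D$ and form a basis at one further point. They give an injection $\cO_C(D)^{\oplus N}\to u^*T_X$ with torsion cokernel, so $H^1(u^*T_X)=0$.

\emph{Step 2: the dimension count.} Let $f$ lie in the fiber of $\phi$ over $((C,q_1,\dots,q_m),p)$. Its domain is $C$ with $b\ge0$ rational trees attached. Each tree has degree at least $s$ by stability and carries at most one marked point. A tree carrying the $i$th marked point is attached at $q_i$; call its degree $k_i$. Let $J$ index the marked points on $C$, and let $u=f|_C$ have degree $e_0$. Then $|J|\ge m-b$ and $e_0\le e-sb$.

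If $H^1(u^*T_X)=0$, let $M\subset\Mor_{e_0}(C,X)$ be the open subset where $H^1$ vanishes. Otherwise let $M=\Mor_{e_0}(C,X)$. The pair $(u,p)$ belongs to
\[
\Sigma=\{(u',p')\in M\times U^m\mid p'_i=u'(q_i)\text{ for }i\in J,\ \ p'_i\in\Gamma_{k_i}(u'(q_i))\text{ for }i\notin J\}.
\]
Only finitely many sets $\Sigma$ can occur and $p$ is general, so $\Sigma$ dominates $X^m$. By $(*)$,
\[
mN\le\dim M+\sum_{i\notin J}(rk_i-1)\le\dim M+r(e-e_0)-b,
\]
where the second inequality adds a term $rk-1\ge0$ for each unmarked tree of degree $k$. By \eqref{eq:fd}, this says that
\begin{equation}\label{eq:excess}
b\le\dim M-\bigl(re_0+N(1-g)\bigr).
\end{equation}

\emph{Step 3: conclusion.} Theorem \ref{theo:dim} and \eqref{eq:excess} give $b\le\epsilon(e-sb)+(N+1)g$. Comparing with \eqref{eq:criterion}, we find $b<m-g$. Thus $|J|>g$, and $H^1(u^*T_X)=0$ by Step 1. Now $M$ has the expected dimension, so \eqref{eq:excess} forces $b=0$. Hence $f=u$, and \eqref{eq:onto} with $J=\{1,\dots,m\}$ shows that $f$ is good.
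\end{proof}

\section{Fano threefolds}

For threefolds the bounds \eqref{eq:trivial} already suffice.

\begin{proof}[Proof of Theorem \ref{theo:threefold}]
Take $A=-K_X$ and $r=1$. Every component of $\Mor_1(\PP^1,X)$ has dimension at least $4>\dim\operatorname{Aut}(\PP^1)$, so an anticanonical line would move and sweep out a divisor. Thus there is no such line. We may take $s=2$, and $(*)$ holds by Lemma \ref{lemm:star}.

Now $\Gamma_1$ is the diagonal, so $w_1=0$. By $(*)$ we have $\Gamma_2\ne X\times X$, so $w_2\le\frac52$. For $k\ge3$ we have $w_k\le3$. Hence $w_k+1\le\frac74k$ for all $k$. With $\epsilon=\frac34$ and $e=3(m+g-1)$, inequality \eqref{eq:criterion} reads $m>35g-9$, and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{Hypersurfaces}

In this section $X\subset\PP^n=\PP(V)$ is a smooth hypersurface of degree $d$ and $A$ is the hyperplane class, so that $N=n-1$ and $r=n+1-d$. We first bound $w_1$, which is the only width in case (2) of Theorem \ref{theo:main} for which \eqref{eq:trivial} is not enough. We then apply Proposition \ref{prop:criterion}.

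\subsection{Lines on hypersurfaces}

\begin{prop}\label{prop:lines}
We have $w_1+1\le\max\{n+1-d,\ (n+1)/2\}$.
\end{prop}

\begin{proof}
Let $F$ be an equation of $X$. Let $I\subset\Gamma_1$ be irreducible and closed, and let $\widehat I$ be its preimage in $(V\smallsetminus0)^2$. Then $F(x+ty)=0$ for all $(x,y)\in\widehat I$ and $t\in\CC$. Expand the gradient as
\[
\nabla F(x+ty)=\sum_{i=0}^{d-1}G_i(x,y)\,t^i .
\]
Here $G_i$ has degree $i$ in $y$, and $G_{d-1}(x,y)=\nabla F(y)$. Let $W(x,y)\subset V^*$ be the span of the $G_i(x,y)$, and let $\delta$ be its largest dimension on $\widehat I$. Then $1\le\delta\le d$.

Let $T\subset V\oplus V$ be the tangent space to $\widehat I$ at a general point $(x,y)$, and put
\[
T_1=\{v\mid (v,0)\in T\},\qquad T_2=\{v\mid (0,v)\in T\}.
\]
By generic smoothness these are the tangent spaces to the fibers of the two projections, and $\dim T_1+\dim T_2=2w(I)+2$. Differentiating $F(x+ty)=0$ shows that $W(x,y)$ annihilates both, so
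\[
\dim(T_1+T_2)\le n+1-\delta.
\]
If $\delta=d$, this gives $w(I)+1\le n+1-d$. If $\delta<d$, we will show that
\[
\dim(T_1\cap T_2)\le\delta.
\]
Adding the two inequalities then gives $2w(I)+2\le n+1$, as required.

We argue as in \cite[\S2.1]{BR21}. The covectors $G_i(x+\tau y,y)$ are the Taylor coefficients at $t=\tau$ of the polynomial curve $\nabla F(x+ty)$, which spans $W(x,y)$. Linearly independent polynomials have nonzero Wronskian. So there are a $\tau\in\CC$ and a dense open $I^\circ\subset\widehat I$ on which the first $\delta$ of these coefficients form a basis of $W(x,y)$. Consider
\[
\rho:I^\circ\to V,\qquad (x,y)\mapsto x+\tau y.
\]
Since $\nabla F(y)\in W(x,y)$, every point of a fiber $\rho^{-1}(z)$ satisfies
\[
\nabla F(y)=\sum_{i=0}^{\delta-1}\lambda_i\,G_i(z,y)\qquad\text{for some }\lambda\in\CC^\delta .
\]
Fix $z$ and $\lambda$. As $\delta<d$, the leading forms of these equations in $y$ are the partial derivatives of $F$, which have no common zero in $\PP^n$. The solution set thus has no points at infinity and is finite. Letting $\lambda$ vary, we see that the fibers of $\rho$ have dimension at most $\delta$. By generic smoothness, $\dim\ker d\rho\le\delta$ at a general point. Finally, $v\mapsto(-\tau v,v)$ embeds $T_1\cap T_2$ in $\ker d\rho$.
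\end{proof}

For $k\ge2$ we have $w_k+1\le n$ by \eqref{eq:trivial}. Hence
\begin{equation}\label{eq:hyp}
w_k+1\le k\cdot\max\{r,\ (n+1)/2\}\qquad\text{for all }k\ge1.
\end{equation}
Theorem \ref{theo:dim} now has the following consequence, which may be of independent interest.

\begin{coro}\label{coro:dim}
For every smooth projective curve $C$ of genus $g$ and every $e\ge0$,
\[
\dim\Mor_e(C,X)\le e\cdot\max\{n+1-d,\ (n+1)/2\}+n-1+g.
\]
In particular, if $d\le(n+1)/2$, then every component of $\Mor_e(\PP^1,X)$ has the expected dimension.
\end{coro}

\subsection{Proof of the main theorem}
For general hypersurfaces we use the following result.

\begin{theo}[{Riedl-Yang \cite[Theorem 3.3]{RY19}}]\label{theo:RY}
Let $X\subset\PP^n$ be a general hypersurface of degree $d\le n-2$. For every $k\ge1$, all fibers of the evaluation map $\Mbar_{0,1}(X,k)\to X$ have dimension $k(n+1-d)-2$.
\end{theo}

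\begin{proof}[Proof of Theorem \ref{theo:main}]
We apply Proposition \ref{prop:criterion} with $s=1$. Let $m\ge(2n+5)g$, and recall that $m\ge3$ if $g=0$.

In case (1), Theorem \ref{theo:RY} gives $\dim\Gamma_k(x)\le rk-1$ for all $x$ and $k$. Thus $(*)$ holds with $U=X$, and by \eqref{eq:trivial} we may take $\epsilon=0$. Inequality \eqref{eq:criterion} becomes $m>(n+1)g$, which holds.

In case (2) we have $2r\ge n$. Thus $(*)$ holds by Lemma \ref{lemm:star}, and by \eqref{eq:hyp} we may take $\epsilon=\frac12$. Inequality \eqref{eq:criterion} becomes $3(m-g)>e+2ng$. Since $e=(n-1)(m+g-1)/r\le2(m+g-1)$, it follows from $m>(2n+5)g-2$.
\end{proof}

We close by recalling why the bound in (2) cannot be raised.

\begin{exam}[{\cite[\S3.1]{BLLRST}}]\label{exam:fermat}
Let $X$ be the Fermat hypersurface of degree $d$, where $(n+3)/2\le d\le n-1$, and let $g\ge1$. If $\zeta^d=-1$, the hyperplane section $x_0=\zeta x_1$ is a cone with vertex $v=(\zeta:1:0:\cdots:0)$. Every point of $X$ lies on a line in $X$, and this line meets the cone. So each general point $p_i$ is joined to $v$ by a chain of two lines. Contract $C$ to $v$ and attach these chains at the $q_i$. The resulting stable map has degree $2m$, while $e\ge2m$ because $2r\le N$. Replacing one line by a multiple cover raises the degree to $e$. Thus the general fiber of $\phi$ contains a map with reducible domain, however large $m$ is.
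\end{exam}

\end{document}
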